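\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\HH}{\mathbb H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\p}{\mathfrak p}
\newcommand{\smallmat}[4]{\bigl(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\bigr)}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
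\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Hida families over abelian fields]{Non-vanishing of special values in Hida families\\ over abelian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the rank of the Nekov\'a\v r--Selmer group $\widetilde H^1_f(K,\T^\dagger)$ of a self-dual Hida family without complex multiplication over abelian number fields $K$ of arbitrary degree. We require that the decomposition groups of $K$ at $2$, at $p$ and at the primes of the tame level be killed by $2$, and we make no assumption on $L$-values. The rank is the number of real characters of $\Gal(K/\Q)$ of generic root number $-1$. The main step is to show that the twist of the family by a non-real character of $\Gal(K/\Q)$ has only finitely many vanishing central values in weight two. For quadratic $K$ the condition is empty, and the result contains a theorem of Longo and Vigni without its analytic hypothesis.
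\end{abstract}

\subjclass[2020]{11F11, 11F67, 11R23}
\keywords{Hida families, Kato's Euler system, $L$-functions, Selmer groups}
\maketitle

\section{Introduction}

Let $p$ be an odd prime, let $N\geq1$ be prime to $p$, and let $\cR$ be the normalization of a primitive branch of the Hida family of tame level $\Gamma_0(N)$. We assume that the branch has no complex multiplication. Nothing is required of its residual representation. The choice of a critical character gives a self-dual twist $\T^\dagger$ of Hida's Galois representation. At an arithmetic prime $\p$ of even weight, $\T^\dagger$ specializes to the self-dual representation $V_\p^\dagger$ of a newform $g_\p$ with trivial character. If $\chi$ is a Dirichlet character with $\chi^2=1$, the root number of $g_\p\otimes\chi$ has the same value $w(\chi)$ for all but finitely many $\p$ (\cite[\S12.7.14]{Ne}). For any Dirichlet character $\chi$ set
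\[ r(\chi):=\begin{cases}1&\text{if $\chi^2=1$ and $w(\chi)=-1$,}\\0&\text{otherwise.}\end{cases} \]

Our subject is the $\cR$-rank of Nekov\'a\v r's Selmer group $\widetilde H^1_f(K,\T^\dagger)$ for an abelian number field $K$. Longo and Vigni treated imaginary quadratic fields. They proved that the rank is $r\in\{0,1\}$ provided that some specialization of weight $2$ and non-trivial nebentype has analytic rank $r$ over $K$ (\cite[Theorem 1.1]{LV}). In their setting a prime divides $N$ exactly, so complex multiplication does not occur. Our main result is the following.

\begin{theorem}\label{main}
Let $K$ be an abelian number field such that
\begin{equation}\tag{H}
\text{the decomposition groups of $K/\Q$ at the primes dividing $2Np$ are killed by $2$.}
\end{equation}
Then the $\cR$-module $\widetilde H^1_f(K,\T^\dagger)$ has rank $\sum_\chi r(\chi)$, where $\chi$ runs over the characters of $\Gal(K/\Q)$.
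\end{theorem}

Condition (H) holds for every quadratic field. It also holds when the primes dividing $2Np$ split completely in $K$, so every finite abelian group occurs as $\Gal(K/\Q)$. For example, the rank does not grow from $\Q$ to a field of odd degree satisfying (H). If $K$ is imaginary quadratic as in \cite{LV}, with character $\epsilon_K$, then $w(1)w(\epsilon_K)=-\epsilon_K(N)$. The rank is therefore $1$ in the indefinite case and $1-w(1)$ in the definite case.

Theorem \ref{main} follows from an analytic statement, whose main case is that of the characters of order greater than $2$.

\begin{theorem}\label{analytic}
Let $\chi$ be a Dirichlet character such that $\chi^2$ is trivial on the decomposition groups at the primes dividing $2Np$. Then
\[ \ord_{s=1}L(g_\p\otimes\chi,s)=r(\chi) \]
for all but finitely many arithmetic primes $\p$ of weight $2$.
\end{theorem}

For $\chi=1$ this is the weight $2$ case of Greenberg's conjecture \cite{Gr}. The results of Howard \cite{Ho1,Ho2}, of Longo and Vigni \cite{LV} and of Fouquet \cite{Fo} all start from a non-vanishing hypothesis at one member of the family. So does Vigni's recent work \cite{Vi}, which starts in higher weight and also needs an assumption on Abel--Jacobi maps. For non-real $\chi$, Kato's theorem \cite{Ka} likewise reduces the problem to finding one non-zero value. In the weight aspect, Xue \cite{Xu} has recently proved, using the Hecke algebra modulo $2$, that almost all central values of sign $+1$ are non-zero for a fixed quadratic twist of the eigenforms of level one.

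The proof goes as follows. For an auxiliary prime $\ell$ with $\chi(\ell)=\pm1$, we consider the local Galois cohomology of the tower of modular curves of $\ell$-power level, as a module over the Iwasawa algebra of $\mathrm{PGL}_2(\Z_\ell)$. We divide it by Kato's classes for $\chi$ and for all quadratic characters of one parity. The quotient detects the vanishing of central values. It is torsion if almost all central values are non-zero at level prime to $\ell$. If it is torsion, almost all central values are non-zero at every $\ell$-power level. This gives an induction on the level, which starts at $\ell=2$ and level one, where ranks are too small to leave an intermediate case. Taking finally $\ell=p$, we find that only $O(p^t)$ forms of level $Np^t$ and weight $2$ are exceptional. The exceptional forms are stable under Galois conjugation, and this bound is incompatible with the growth of Hecke fields in the family.

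Several ideas are borrowed. The estimates for Iwasawa modules are those of Harris \cite{Ha} and Fu \cite{Fu}. Kato's classes in completed homology have been studied by Nakamura \cite{Na} and by Colmez and Wang \cite{CW}. The two submodules given by quadratic twists play the role of the local sign decomposition of \cite{BKNO}. The induction imitates the killing of ramification in \cite{KW}. Section \ref{sec-der} uses the formula of Bertolini, Darmon and Prasanna \cite{BDP}, and the growth of Hecke fields is a statement of Hida \cite{Hi2}.

We expect both theorems to hold without (H), but we have not been able to remove it. The condition at a prime $\ell$ is what allows us to compare $\chi$ with quadratic characters locally at $\ell$. We also prove nothing about complex derivatives in weight greater than $2$.

\vskip2mm
\noindent\emph{Convention.} We view $\bar\Q$ inside $\C$ and fix an embedding $\bar\Q\hookrightarrow\bar\Q_\ell$ for each prime $\ell$. The absolute Galois group of a field $L$ is $\cG_L$. Weights are even, twists of newforms are primitive, and $w(g)$ is the root number of a newform $g$ with trivial character.

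\section{Hida families and their Hecke fields}\label{sec-hida}

\subsection{Notation}
Put $\Lambda:=\Z_p[\![1+p\Z_p]\!]$, $u:=1+p$ and $\tau:=[u]$. The ring $\cR$ is finite over $\Lambda$. We regard an arithmetic prime $\p$ of weight $k$ as a homomorphism $\cR\to\bar\Q_p$ with $\tau\mapsto\zeta u^{k-2}$, where $\zeta\in\mu_{p^\infty}$. The critical character $\theta:\Z_p^\times\to\cR^\times$ specializes to $z\mapsto z^{k/2-1}\psi_\p(z)$ with $\psi_\p$ of finite order. The ordinary eigenform $f_\p$ has character $\psi_\p^2$, and $g_\p=f_\p\otimes\psi_\p^{-1}$. If $\psi_\p$ has conductor $p^t$ with $t\geq2$, then $f_\p$ is new of level $Np^t$.

For $\T^\dagger$ we take any stable lattice in the twisted representation over the fraction field of $\cR$, with the induced ordinary filtration. The ranks we compute do not depend on this choice. For $q\nmid Np$ the trace of Frobenius on $\T^\dagger$ is $t_q:=T_q\theta(q)^{-1}$. Its value $t_q(\p)=q^{1-k/2}a_q(g_\p)$ is totally real and integral away from $q$, and its conjugates are bounded by $2\sqrt q$.

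\subsection{Growth of Hecke fields}
Let $C:=\Q(\mu_{p^\infty})$.

\begin{theorem}\label{hecke}
For every $d$, only finitely many $\p$ of weight $2$ satisfy $[C(f_\p):C]\leq d$.
\end{theorem}

This is Hida's horizontal theorem \cite{Hi2}. We include a proof that uses no finiteness statement for Weil numbers of bounded degree over $C$. Such statements are delicate, as the roots of $X^2-(\zeta+\zeta^{-1})X+q$ show. The use of sums of roots of unity in the first step comes from Stubley \cite{St}.

Suppose that the bound holds on an infinite set $\Sigma$. Let $a$ denote $U_p$ or one of the $t_q$.

\begin{lemma}\label{integral}
The element $a$ is integral over $\Z[\tau^e\mid e\in\Z_p]$.
\end{lemma}

\begin{proof}
For $\p\in\Sigma$, the minimal polynomial of $a(\p)$ over $C$ has bounded degree. Its coefficients are integers of $C$ with bounded conjugates. Write such a coefficient as $\alpha=\sum_{0\leq i<p^{n-1}}\alpha_i\zeta^i$, with $\zeta$ of order $p^n$ and $\alpha_i\in\Z[\mu_p]$. The mean of $|\alpha|^2$ over the conjugates is the sum of the corresponding means for the $\alpha_i$, and each non-zero $\alpha_i$ contributes at least $1$. Hence $\alpha$ is a sum of boundedly many terms $\pm\xi$ with $\xi\in\mu_{p^\infty}$. After shrinking $\Sigma$, we get a monic $\Phi\in\Z[z_1,\dots,z_r][X]$ and points $\xi(\p)\in\mu_{p^\infty}^r$ with $\Phi(\xi(\p),a(\p))=0$.

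Let $\Psi\in\Lambda[z]$ be the product of the $\Phi(z,a')$ over the conjugates $a'$ of $a$ over the fraction field of $\Lambda$. It vanishes at the torsion points $(\tau(\p),\xi(\p))$. By Monsky's theorem \cite{Mo}, the $p$-power torsion zeros of a power series over $\Z_p$ form a finite union of cosets of divisible subgroups. One of these cosets has infinite first projection. So $\Psi$ vanishes on a set
\[ \{(\zeta_0\zeta^{p^s},\xi_1\zeta^{e_1},\dots,\xi_r\zeta^{e_r})\mid\zeta\in\mu_{p^\infty}\},\qquad e_i\in\Z_p. \]
By Weierstrass preparation the same identity holds with $\zeta$ replaced by a variable $\tau'$. Embed $\Lambda$ in a power series ring in $\tau'-1$ by $\tau\mapsto\zeta_0\tau'^{p^s}$. Then some $a'$ is integral over $\Z[\xi_i\tau'^{e_i}]$. Each $\xi_i\tau'^{e_i}$ has a power of the form $\tau^e$, so the lemma holds for $a'$ and hence for $a$.
\end{proof}

Work in an algebraic closure of the fraction field of $\cR$, and extend $e\mapsto\tau^e$ to a homomorphism on $\Q_p$. Likewise extend $e\mapsto u^{2e}$ to a homomorphism $\beta:\Q_p\to\bar\Q_p^\times$. Let $j\geq0$ and let $\zeta:\Q_p\to\mu_{p^\infty}$ be a continuous character. By lying over, the ring generated by $\cR$, $\bar\Q_p$ and the $\tau^e$ has a $\bar\Q_p$-valued point $\p_{j,\zeta}$ with $\tau^e\mapsto\beta(e)^j\zeta(e)$. Its restriction to $\cR$ is arithmetic of weight $2j+2$.

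The functions $\zeta\mapsto\zeta(e)$ are distinct characters, so they span a group algebra, which is a domain. We say that a property holds for \emph{general} $\zeta$ if it holds outside the zero set of a non-zero element of this algebra. Finitely many such conditions, and their translates, can be met at once.

The ring $\cE:=\bigoplus_{e\in\Q_p}\bar\Q\tau^e$ is a union of Laurent polynomial rings, so it is normal. By Lemma \ref{integral}, the minimal polynomial of $a$ over its fraction field lies in $\cE[X]$. Call $e$ an \emph{exponent} of $a$ if $\tau^e$ occurs in this polynomial. Choose a basis $e_1,\dots,e_r$ of the group generated by the exponents, and write the polynomial as $\Phi_a(\tau^{e_1},\dots,\tau^{e_r},X)$. Then $\Phi_a(z_1^n,\dots,z_r^n,X)$ is absolutely irreducible for every $n\geq1$. Put $b:=(\beta(e_i))_i$ and $z_\zeta:=(\zeta(e_i))_i$. The points $z_\zeta$ form a Zariski dense torsion subgroup of $\mathbb G_m^r$.

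\begin{lemma}\label{algebraic}
The number $\beta(e)$ is algebraic for every exponent $e$ of $a$. Moreover, the Galois closure of $C(\mu_{p-1},f_\p)$ over $C$ has degree at most a constant $d'$ for all $\p=\p_{j,\zeta}$.
\end{lemma}

\begin{proof}
Let $\sigma\in\mathrm{Aut}(\bar\Q_p/\bar\Q)$. At $z=z_\zeta$, the polynomials $\Phi_a(bz,X)$ and $\Phi_a(\sigma(b)z,X)$ share the algebraic root $a(\p_{1,\zeta})$. So their resultant vanishes identically. They are monic and irreducible, hence equal. Thus $\sigma$ fixes $\beta(e)$.

Taking $a=U_p$, we see that $U_p(\p_{j,\zeta})$ has bounded degree over $C$. An automorphism fixing $C$, $\mu_{p-1}$ and $U_p(\p)$ takes $f_\p$ to an ordinary eigenform of the same weight, level and character. By \cite{Hi1} the number of these is bounded independently of $\p$.
\end{proof}

\begin{lemma}\label{weil}
There is a finite extension $C'/C$ with the following property. If $e$ is an exponent of some $t_q$, then $\beta(e)$ lies in $C'$, is a unit away from $q$, and has all its conjugates on the unit circle.
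\end{lemma}

\begin{proof}
We use \cite[Theorem 2.1]{Za}. It says that if a cover of $\mathbb G_m^r$ over a number field $L$ stays irreducible after pull-back by every power map, then its fibres over torsion points outside a proper closed subset are irreducible over $L(\mu_\infty)$. Take $a=t_q$ and fix $j$. For general $\zeta$, all roots of $\Phi_a(b^jz_\zeta,X)$ are then conjugates of $t_q(\p_{j,\zeta})$ over $C$. Let $\sum c_e\tau^e$ be a coefficient of the minimal polynomial of $t_q$. It follows that
\begin{equation}\label{coef}
\sum_ec_e\beta(e)^j\zeta(e)
\end{equation}
is totally real and integral away from $q$, and that its conjugates are bounded independently of $j$ and $\zeta$. It also lies in the Galois closure of Lemma \ref{algebraic}.

Choose a finite subgroup $Z$ of $\{z_\zeta\}$ on which the exponents give distinct characters. Apply Fourier inversion on a coset of $Z$ consisting of general points. We find that $|Z|c_e\beta(e)^j$ is integral away from $q$, with conjugates bounded independently of $j$. Letting $j$ grow, we see that $\beta(e)$ is integral away from $q$ and that its conjugates have absolute value at most $1$. Since \eqref{coef} is real, $-e$ is an exponent too. This proves the last two assertions.

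Fix $j\in\{0,1\}$ and finitely many primes $q$. Consider the extension of $C$ generated by all the corresponding numbers $c_e\beta(e)^j$. Each non-trivial $C$-embedding of it changes one of the functions \eqref{coef}. So for general $\zeta$ it is generated by their values, and its degree is at most $d'$. The field $C_j$ obtained from all $q$ is therefore finite over $C$, and we take $C':=C_0C_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hecke}]
Since $C$ is totally ramified at $p$, the field $C'\cap\Q_p$ is a number field. Let $L$ be its Galois closure, and let $c$ be a complex conjugation. Suppose that $q\nmid Np$ is unramified in $L$, with Frobenius conjugate to $c$. If $e$ is an exponent of $t_q$, then some $p$-power $\beta'$ of $\beta(e)$ lies in $C'\cap\Q_p$. Each place of $L$ above $q$ is fixed by a complex conjugation, and that conjugation inverts $\beta'$. Hence $\beta'$ is a unit everywhere. It is then a root of unity, which forces $e=0$. So $t_q$ is constant.

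By Chebotarev's theorem, the function $\sigma\mapsto\mathrm{tr}(c\sigma)$ on $\cG_L$ is the same for $V_\p^\dagger$ and $V_{\p'}^\dagger$, where $\p=\p_{0,\zeta}$ and $\p'=\p_{1,\zeta}$. Both representations are absolutely irreducible on $\cG_L$, because there is no complex multiplication (\cite{Ri}). They share a non-zero matrix coefficient, so they are isomorphic on $\cG_L$. This is absurd, since their Hodge--Tate weights differ.
\end{proof}

\section{Ranks of Iwasawa modules}\label{sec-iw}

Let $\ell$ be any prime, possibly $2$. Put $G:=\mathrm{PGL}_2(\Z_\ell)$. Let $G_n$ be its principal congruence subgroups, and let $B_t$ be the subgroup of matrices that are upper triangular modulo $\ell^t$. Let $\cO$ be the ring of integers of a finite extension of $\Q_\ell$, and set $\Omega:=\cO[\![G]\!][1/\ell]$. All $\Omega$-modules will be finitely generated.

If $U\subset G$ is open, pro-$\ell$ and torsion-free, then $\cO[\![U]\!]$ is a noetherian domain. The ring $\Omega$ is prime, since $G$ has no non-trivial finite normal subgroup. Both facts are in \cite{AB}. We define
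\[ \rk X:=[G:U]^{-1}\operatorname{rank}_{\cO[\![U]\!]}X. \]
This is additive and independent of $U$. We call $X$ \emph{torsion} if $\rk X=0$. Finally, let $W_k$ be the self-dual representation $\mathrm{Sym}^{k-2}\otimes\det^{1-k/2}$ of $G$ over $\bar\Q_\ell$.

\begin{proposition}\label{torsion}
Let $X$ be a torsion $\Omega$-module.
\begin{itemize}
\item[(a)] $\dim\Hom_{G_n}(X,\bar\Q_\ell)=O(\ell^{2n})$.
\item[(b)] For every open $U\subset G$, the dimension of $\Hom_U(X,W_k)$ is bounded independently of $k$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) is Harris's theorem (\cite{Ha}, \cite{BLLS}). Part (b) is due to Fu \cite{Fu}; we give an argument that includes $\ell=2$. Choose $n\geq3$ with $G_n\subset U$. It suffices to bound $\dim\ker(\nu\mid W_k)$ for a non-zero $\nu\in\Z_\ell[\![G_n]\!]$. We work with the $\Q_\ell$-form of $W_k$ and write $k=2j+2$.

Let $x,y,z$ be $\ell$ times the classes of $\smallmat0100$, $\smallmat0010$, $\smallmat1000$ in $\mathfrak{pgl}_2(\Z_\ell)$. Let $\cU$ be the $\ell$-adic completion of the enveloping algebra of their span. Then $\cU/\ell=\F_\ell[x,y,z]$. The central element $\Delta:=yx+z^2+\ell z$ acts on $W_k$ by $\ell^2j(j+1)$. The ring $\cU$ is topologically free over $\Z_\ell\langle\Delta\rangle$ on the monomials $\mu$ of the form $x^az^b$ or $y^az^b$.

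The generators $\exp(\ell^{n-1}x)$, $\exp(\ell^{n-1}y)$, $\exp(\ell^{n-1}z)$ of $G_n$ lie in $1+\ell\cU$. So $\nu$ acts on every $W_k$ as one element $\sum\nu_\mu(\Delta)\mu$ of $\cU$. This element is non-zero, because the matrix coefficients of the $W_k$ span a dense space of continuous functions on $G_n$. The ideal generated by the $\nu_\mu$ is generated by those with $\deg\mu\leq d$, for some $d$, and it has finitely many zeros. Hence, for all but finitely many $k$, the element $\nu$ acts on $W_k$ as a non-zero multiple of some $\nu'=\sum a_\mu\mu$. Here $a_\mu\in\Z_\ell$, and $a_\mu$ is a unit for some $\mu$ of degree at most $d$.

The image $R$ of $\cU$ in $\End(W_k)$ is a lattice of rank $(2j+1)^2$. Its reduction $R/\ell$ is a quotient of the graded domain $S:=\F_\ell[x,y,z]/(xy+z^2)$. The element $x^a\prod_{i=-j}^{j-a}(z-\ell i)$ kills $W_k$, and there is a similar relation with $y$. So all monomials of degree $2j+1$ vanish in $R/\ell$. As $\dim S_i=2i+1$, we get $R/\ell=S/S_{>2j}$.

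The kernel of $\nu'$ on this ring lies in degrees greater than $2j-d$, so it has dimension at most $2d(2j+1)$. The same bound holds for left multiplication by $\nu'$ on $\End(W_k)$. Therefore $\dim\ker(\nu\mid W_k)\leq2d$.
\end{proof}

Put $X_k:=(X\otimes W_k)_G$. This is a right exact functor of $X$, and its dual is $\Hom_G(X,W_k)$.

\begin{corollary}\label{growth}
Let $X$ be an $\Omega$-module and write $\rk X=a/b$.
\begin{itemize}
\item[(a)] There are maps $\Omega^a\to X^b$ and $X^b\to\Omega^a$ with torsion cokernels.
\item[(b)] $\dim X_k=k\rk X+O(1)$.
\item[(c)] If $Y\subset X$, the image of $Y_k\to X_k$ has dimension $k\rk Y+O(1)$.
\end{itemize}
\end{corollary}

\begin{proof}
The ring of fractions of $\Omega$ is obtained by inverting the non-zero elements of $\cO[\![G_3]\!]$. It is simple artinian, so $X^b$ and $\Omega^a$ become isomorphic over it. Clearing denominators gives (a). Part (b) follows from (a) and Proposition \ref{torsion}(b). For (c), apply (b) to $X$ and $X/Y$.
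\end{proof}

\section{Review of Kato's classes}\label{sec-kato}

Keep the prime $\ell$, and let $M\geq1$ be prime to $\ell$.

\subsection{The tower of modular curves}
As in \cite{Ka}, let $Y(\ell^n,M\ell^n)$ classify elliptic curves with a basis of the $\ell^n$-torsion and a point of order $M$. Form the inverse limit of the groups $H^1(Y(\ell^n,M\ell^n)_{\bar\Q},\cO(1))$ under the trace maps. Take coinvariants under the centre of $\mathrm{GL}_2(\Z_\ell)$ and the diamond operators modulo $M$, and invert $\ell$. The result $\HH(M)$ is an $\Omega$-module with a commuting action of $\cG_\Q$. It is finitely generated by the theory of Manin symbols. Since affine curves have no $H^2$, for a finite-dimensional representation $W$ of $G$ we have
\[ (\HH(M)\otimes W)_G=H^1\bigl(Y_0(M)_{\bar\Q},\mathcal W(1)\bigr), \]
where $\mathcal W$ is the associated local system on the modular stack.

An isogeny of degree prime to $\ell$ identifies projectivized Tate modules. So the operators $T_q$ for $q\nmid M\ell$, the Atkin--Lehner involution $w_M$ and the degeneracy maps are defined, and they commute with $\Omega$ and $\cG_\Q$. Fix $\epsilon\in\{\pm1\}$. Let $\HH$ be the quotient of $\HH(M)$ by the images of the $\HH(M')$ for the proper divisors $M'$ of $M$ and by the image of $w_M-\epsilon$.

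For a newform $g$ with trivial character, let $V_g$ be its self-dual $\ell$-adic representation. Let $\mathcal N_k$ be the set of newforms of weight $k$ on $\Gamma_0(M)$ with $w_M$-eigenvalue $\epsilon$. Up to an Eisenstein part of bounded dimension, $\HH_k$ is $\bigoplus_{g\in\mathcal N_k}V_g$. By Corollary \ref{growth},
\begin{equation}\label{sigma}
|\mathcal N_k|=\sigma k+O(1),\qquad\text{where }\sigma:=\tfrac12\rk\HH.
\end{equation}

Let $\chi$ be a primitive Dirichlet character with values in $\cO$, of conductor $m$ prime to $M\ell$. Set
\[ \cH:=H^1(\Q_\ell,\HH\otimes\chi). \]
This module depends on $\chi$ only through $\chi(\ell)$.

\begin{lemma}\label{localrank}
The $\Omega$-module $\cH$ is finitely generated, and $\rk\cH\leq2\sigma$.
\end{lemma}

\begin{proof}
The group $\cG_{\Q_\ell}$ has a finite set of topological generators (\cite[Theorem 7.4.1]{NSW}), say $d$ of them. So the cocycles and the coboundaries form submodules $B^1\subset Z^1\subset\HH^d$. The image of $(Z^1)_k$ in $\HH_k^d$ consists of cocycles. The image of $(B^1)_k$ is the space of all coboundaries. By Corollary \ref{growth}(c),
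\[ k\rk\cH\leq\dim H^1(\Q_\ell,\HH_k\otimes\chi)+O(1). \]
For $k\geq4$ the Hodge--Tate weights $k/2$ and $1-k/2$ of $V_g$ differ from $0$ and $1$. Hence $V_g\otimes\chi$ has no local $H^0$ or $H^2$, and its local $H^1$ has dimension $2$. Now use \eqref{sigma}.
\end{proof}

\subsection{Dual exponentials}
We consider newforms $g=f\otimes\psi^{-1}$ with trivial character, where $f$ is new of weight $k$, level $M\ell^t$ and character $\psi^2$, and $\psi$ is a character modulo $\ell^t$. Two types will be needed:
\begin{itemize}
\item[(I)] $\psi=1$ and $k\geq8$;
\item[(II)] $k=2$, $\ell$ is odd, $t\geq2$ and $\psi^2$ has conductor $\ell^t$.
\end{itemize}
Let $W_g$ be induced to $G$ from the representation $W_k\otimes\psi(a/d)^{\pm1}$ of $B_t$, where $a,d$ are the diagonal entries. In type (II) it is trivial on $G_t$, and it is irreducible of dimension $\ell^t+\ell^{t-1}$ by \cite{Ca}. The sign of the exponent is chosen so that the $f$-quotient of the cohomology of $Y_1(M\ell^t)$, twisted by $\psi^{-1}$, is a quotient $V_g$ of $(\HH(M)\otimes W_g)_G$. For one value of $\epsilon$ we obtain a non-zero equivariant map
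\[ \pi_g:\HH\longrightarrow V_g\otimes W_g^\vee. \]
The dual exponential of $V_g\otimes\chi$ takes values in a line. Composing with it gives an $\Omega$-linear map
\[ \lambda_g:\cH\longrightarrow W_g^\vee. \]
It is an eigenvector for the $T_q$, with eigenvalues $q^{1-k/2}a_q(g)$. Consequently, in a fixed weight, the $\lambda_g$ that induce non-zero maps on a Hecke-stable subquotient of $\cH$ are linearly independent on it.

\subsection{Construction of the classes}
Fix $t_0\geq1$ and integers $c,d>1$ congruent to $1$ modulo $6Mm\ell^{t_0}$. Kato's elements ${}_{c,d}z_{L,L}\in K_2(Y(L))$, for $L=Mm\ell^n$ and $n\geq2$, are compatible under norms (\cite[\S2]{Ka}). Translate them by $\xi\in\mathrm{SL}_2(\Z/Mm)$ and push them down to $Y(\ell^n,M\ell^n)\otimes\Q(\mu_m)$. Then take Chern classes, remove one Tate twist by means of the Weil pairing, and project to the $\chi$-part. This gives classes
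\[ z_\chi(\xi)\in H^1(\Q,\HH\otimes\chi). \]
Let $\cZ_\chi\subset\cH$ be the Hecke-stable $\Omega$-submodule generated by their localizations at $\ell$.

We recall three results from \cite{Ka}. Let $S$ be the set of primes dividing $Mm\ell$. For $1\leq j\leq k-1$ and $\xi\in\mathrm{SL}_2(\Z)$, Kato defines classes ${}_{c,d}z^{(\ell)}_{m\ell^n}(f,r,j,\xi,S)$ in $H^1(\Q(\mu_{m\ell^n}),V(f)(k-r))$. He also defines modular symbols $\delta(f,j,\xi)$ in the Betti realization of $f$. Write $f^*$ for the complex conjugate of $f$.
\begin{itemize}
\item[(K1)] (Theorems 6.6 and 9.7.) Suppose that $r=k-1$ and that $c\equiv d\equiv1$ modulo the level of $f$. Let $\phi$ be a character modulo $m\ell^n$ and put $\pm=\phi(-1)$. The $\phi$-part of the dual exponential of the class is a multiple of $f$, and the $\pm$-part of its period is
\[ \bigl(c^2-c^{k-j}\bar\phi(c)\bigr)\bigl(d^2-d^j\bar\phi(d)\bigr)\,L_S(f^*,\phi,k-1)\,\delta(f,j,\xi)^\pm. \]
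\item[(K2)] (Theorems 12.4 and 12.5.) The cyclotomic Iwasawa cohomology $\mathbf H^1$ of a newform $h$ is free of rank one after inverting $\ell$. It contains an element $\mathbf z$ with the following property. For $1\leq r\leq k-1$ and $\phi$ of $\ell$-power conductor, the dual exponential of $\mathbf z$ at $(r,\phi)$ is $L_{\{\ell\}}(h^*,\phi,r)$ divided by a period depending only on $r$ and $\phi(-1)$.
\item[(K3)] (Theorem 13.6.) The $\delta(f,j,\xi)$ span the Betti realization of $f$.
\end{itemize}

\begin{proposition}\label{kato}
Let $g$ be of type \emph{(I)} with $t\leq t_0$, or of type \emph{(II)}. Then
\[ \lambda_g(\cZ_\chi)=0\iff L(g\otimes\chi,k/2)=0. \]
\end{proposition}

\begin{proof}
The space $W_g$ is spanned by the $\mathrm{SL}_2(\Z_\ell)$-translates of the monomials in $W_k$. Moreover, $\mathrm{SL}_2(\Z)$ is dense in $\mathrm{SL}_2(\Z/Mm)\times\mathrm{SL}_2(\Z_\ell)$. Pairing with a monomial is the twisting operation of \cite[\S8.4]{Ka} with $r=k/2$. So the coordinates of the $\pi_g(z_\chi(\xi))$ span the same space as the relevant character components of the classes
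\[ {}_{c,d}z^{(\ell)}_{m\ell^t}(f,k/2,j,\xi,S),\qquad1\leq j\leq k-1,\quad\xi\in\mathrm{SL}_2(\Z). \]
The $L$-value attached to this component is $L_S(g\otimes\chi^{\pm1},k/2)$. The omitted Euler factors do not vanish at $k/2$, and $g$ has real coefficients. So this value vanishes exactly when $L(g\otimes\chi,k/2)$ does.

\emph{Type} (II). Let $(c',d')$ be another admissible pair. The identity ${}_cg_{\alpha,\beta}=g_{\alpha,\beta}^{c^2}/g_{c\alpha,c\beta}$ between Siegel units shows that
\[ \nu(c',d')\,z_\chi^{c,d}(\xi)=\nu(c,d)\,z_\chi^{c',d'}(\xi). \]
Here $\nu(c,d)\in\Omega$ is a product of two factors $c^2-c\gamma$ and $d^2-d\gamma'$ with $\gamma,\gamma'\in G$ diagonal. These factors are invertible on $W_g^\vee$, on which $G$ acts through a finite quotient. So we may assume that $c\equiv d\equiv1$ modulo $\ell^t$. Since $k/2=k-1$, the claim follows from (K1) and (K3).

\emph{Type} (I). We follow the proof of \cite[Lemma 13.10]{Ka}. As $n$ varies, the $\chi$-parts of the classes form an element $\mathbf z(j,\xi)$ of $\mathbf H^1$ for the twist $h$ of $f$ by $\chi^{\pm1}$. The different values of $r$ correspond to its Tate twists. Restrict to the component of the cyclotomic weight space containing the central point $(k/2,1)$. It contains infinitely many points $(k-1,\phi)$, all of one sign $\pm$. The $L$-values at these points are non-zero, by absolute convergence. Comparing (K1) and (K2) there gives
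\[ \mathbf z(j,\xi)=\kappa(j,\xi)\,\mu_j\,P\,\mathbf z. \]
The constant $\kappa(j,\xi)$ is non-zero if and only if $\delta(f,j,\xi)^\pm\neq0$. The Iwasawa function $P$ interpolates the inverse Euler factors at the primes dividing $M$. The Iwasawa function $\mu_j$ interpolates the first two factors in (K1), and its central value is
\[ (c^2-c^{k/2+1-j})(d^2-d^{j+1-k/2}). \]
If $L(g\otimes\chi,k/2)=0$, then (K2) shows that all the dual exponentials vanish at the centre.

For the converse take $\xi=1$ and $j\in\{k-2,k-1\}$. Then $\mu_j$ is non-zero at the centre, as $k\geq8$. The symbol $\delta(f,j,1)$ is given by the path from $0$ to $i\infty$ with a monomial coefficient. It is non-zero because $L(f,j)\neq0$. It is an eigenvector for complex conjugation, with opposite eigenvalues for the two values of $j$. So $\kappa(j,1)\neq0$ for one of them, and the converse follows.
\end{proof}

\section{Non-vanishing of special values}\label{sec-val}

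In this section $\chi$ is either trivial or satisfies $\chi^2\neq1$. We assume that $\chi(q)=\pm1$ for every prime $q\mid2M\ell$.

\begin{definition}
A newform $g$ of weight $k$ with trivial character is \emph{exceptional} if $L(g\otimes\chi,k/2)=0$ and, in the case $\chi=1$, also $w(g)=+1$. We write $P(M)$ for the assertion that the number of exceptional newforms of level $M$ and weight $k$ is bounded independently of $k$.
\end{definition}

\subsection{Level one}

\begin{lemma}\label{moment}
Let $k\to\infty$ in a class modulo $4$, with $4\mid k$ if $\chi=1$. Then the number of eigenforms $f$ of level one and weight $k$ with $L(f\otimes\chi,k/2)\neq0$ tends to infinity.
\end{lemma}

\begin{proof}
Put $\tilde a_n(f):=a_n(f)n^{(1-k)/2}$ and $\varepsilon:=i^k\tau(\chi)^2/m$, where $\tau(\chi)$ is the Gauss sum. The functional equation gives
\[ L(f\otimes\chi,k/2)=\sum_{n\geq1}\frac{\tilde a_n(f)}{\sqrt n}\bigl(\chi(n)+\varepsilon\bar\chi(n)\bigr)\frac{\Gamma(k/2,2\pi n/m)}{\Gamma(k/2)}. \]
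The last factor lies in $[0,1]$, tends to $1$ for fixed $n$, and decays exponentially for $n>mk$. With the harmonic weights $\omega_f$, Petersson's formula reads $\sum_f\omega_f\tilde a_n(f)\tilde a_{n'}(f)=\delta_{n,n'}+O(2^{-k})$ for $nn'\leq k^2/10^4$ (\cite[Lemma 2.1]{RS}). Hence, for fixed $n$,
\[ \sum_f\omega_f\,\tilde a_n(f)\,L(f\otimes\chi,k/2)\longrightarrow\frac{\chi(n)+\varepsilon\bar\chi(n)}{\sqrt n}. \]
Our assumptions allow us to choose $n$ with non-zero limit. Each term of the sum is $O(k^{-1/3})$, by Deligne's bound and the estimate $\omega_f\ll k^{-1+\delta}$ of \cite{HL}. The lemma follows.
\end{proof}

\subsection{Comparison with quadratic twists}
For $s\in\{\pm1\}$, let $\mathcal X^s$ be the set of primitive quadratic characters $\eta$ such that $\eta(-1)=s$ and $\eta(q)=\chi(q)$ for all $q\mid M\ell$. Since $\eta(\ell)=\chi(\ell)$, the modules $\cZ_\eta$ lie in the same $\cH$ as $\cZ_\chi$. This is the point of the hypothesis on $\chi$. Define
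\[ \cZ^s:=\sum_{\eta\in\mathcal X^s}\cZ_\eta,\qquad Q^s:=\cH/(\cZ^{-s}+\cZ_\chi). \]

Let $g$ be as in Proposition \ref{kato}, of conductor $N_g$, and put $s(g):=w(g)\chi(N_g)$. For $\eta\in\mathcal X^s$ we have $w(g\otimes\eta)=w(g)\eta(-N_g)=s\cdot s(g)$. By \cite[Theorem B]{FH}, when this sign is $+1$ some $\eta\in\mathcal X^s$ has $L(g\otimes\eta,k/2)\neq0$. So Proposition \ref{kato} gives
\begin{equation}\label{signs}
\lambda_g(\cZ^{s(g)})\neq0,\qquad\lambda_g(\cZ^{-s(g)})=0.
\end{equation}
In particular, if $g$ is exceptional then $\lambda_g$ is a non-zero map on $Q^{s(g)}$. In what follows $s$ is arbitrary if $\chi\neq1$, and $s=+1$ if $\chi=1$.

\begin{proposition}\label{up}
Suppose that $P(M)$ holds, or that $(M,\ell)=(1,2)$. Then $Q^s$ is torsion, for all choices of $\epsilon$ and $t_0$.
\end{proposition}

\begin{proof}
For $g\in\mathcal N_k$ we have $s(g)=(-1)^{k/2}\epsilon\chi(M)$. This depends only on $k$ modulo $4$, and it takes both values.

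First let $k\to\infty$ with $s(g)=-s$. By \eqref{signs}, the $\lambda_g$ with $g\in\mathcal N_k$ are non-zero on $\cZ^{-s}$, hence independent on it. Corollary \ref{growth} and \eqref{sigma} give $\rk\cZ^{-s}\geq\sigma$.

Next let $k\to\infty$ with $s(g)=s$. Every $\lambda_g$ now induces a map on
\[ X:=(\cZ^{-s}+\cZ_\chi)/\cZ^{-s}, \]
and this map is non-zero unless $g$ is exceptional. If $P(M)$ holds, we get $\rk X\geq\sigma$. Then Lemma \ref{localrank} yields $\rk Q^s\leq2\sigma-\sigma-\sigma=0$.

Now let $(M,\ell)=(1,2)$. We may take $\epsilon=+1$, since otherwise $\HH=0$, and then $\sigma=1/12$. By Lemma \ref{moment} and Proposition \ref{torsion}(b), the module $X$ is not torsion. Consider the subgroup $U\subset G$ of classes of matrices $\smallmat abcd$ with $c\equiv0$ and $a\equiv d$ modulo $4$. It is pro-$2$ of index $12$. An element of order $2$ in $G$ has trace zero, whereas traces in $U$ are congruent to $2$ modulo $4$. So $U$ is torsion-free, and all ranks lie in $\frac1{12}\Z$. Thus $\rk X\geq1/12=\sigma$, and we conclude as before.
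\end{proof}

\begin{corollary}\label{weight}
Let $M\geq1$, and suppose that $\chi(q)=\pm1$ for all $q\mid2M$. Then $P(M)$ holds.
\end{corollary}

\begin{proof}
Suppose that the modules $Q^s$ attached to a pair $(M,\ell)$ are torsion. Fix $t\geq0$ and take $t_0\geq t$. For $k\geq8$, the exceptional newforms of level $M\ell^t$ give independent elements of the spaces $\Hom_{B_t}(Q^s,W_k)$, for the various $s$ and $\epsilon$. By Proposition \ref{torsion}(b), $P(M\ell^t)$ holds.

Applying this to $(1,2)$ with $t=0$ gives $P(1)$. In general, Proposition \ref{up} now shows that $P(M)$ implies $P(M\ell^t)$. We finish by induction on the number of prime factors of the level.
\end{proof}

\begin{theorem}\label{count0}
Let $M$ be prime to $p$, and suppose that $\chi(q)=\pm1$ for all $q\mid2Mp$. Take $\ell=p$. Then the number of exceptional forms of type \emph{(II)} with parameter $t$ is $O(p^t)$.
\end{theorem}

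\begin{proof}
The modules $Q^s$ are torsion, by Corollary \ref{weight} and Proposition \ref{up}. An exceptional $g$ gives a non-zero map from one of them to the irreducible representation $W_g^\vee$. Its coordinates are $p^t+p^{t-1}$ independent $G_t$-invariant linear forms. Different $g$ have different Hecke eigenvalues. By Proposition \ref{torsion}(a), there are only $O(p^{2t})$ independent such forms in all.
\end{proof}

\section{Non-vanishing of central derivatives}\label{sec-der}

Here $\ell=p$, $\chi=1$ and $\cO=\Z_p$, and $M$ is any integer prime to $p$. Let $\mathfrak h$ be the closure of $\Z_p[T_q\mid q\nmid Mp]$ in the endomorphisms of a stable lattice of $\HH(M)$. It is a compact ring, and each $g$ of type (II) defines a character of it. Call a fundamental discriminant $D<-4$ \emph{admissible} if all primes dividing $2Mp$ split in $\Q(\sqrt D)$. Let $\epsilon_D$ be its character.

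\begin{proposition}\label{bdp}
For each admissible $D$ there is $\mathcal L_D\in\mathfrak h$ such that, for all $g$ of type \emph{(II)},
\[ \mathcal L_D(g)\neq0\iff\ord_{s=1}L(g,s)L(g\otimes\epsilon_D,s)=1. \]
\end{proposition}

\begin{proof}
The form $g$ has level $Mp^{2t}$ and $a_p(g)=0$. Write
\[ g^\flat:=\sum_{(n,Mp)=1}a_n(g)q^n=\sum_{d\mid M}b_d\,g(dz),\qquad F_g:=\sum_{(n,Mp)=1}\frac{a_n(g)}{n}q^n. \]
The number $\sum b_d/d$ is a product of inverse Euler factors at $s=1$, so it is non-zero. The series $F_g$ is the limit of $(q\,d/dq)^{(p-1)p^i-1}g^\flat$. It is therefore a $p$-adic modular function of tame level $\Gamma_0(M^2)$ (\cite{Kz}).

Fix a cyclic ideal $\mathfrak n$ of norm $M^2$ in $\Q(\sqrt D)$. Let $x_{\mathfrak a}$ be the ordinary CM points $(\C/\mathfrak a,\mathfrak n^{-1}\mathfrak a/\mathfrak a)$, with $\mathfrak a$ running over the class group. This set is stable under Frobenius. So $F\mapsto\sum F(x_{\mathfrak a})$ is a $\Z_p$-valued functional on $p$-adic modular functions over $\Z_p$. By the $q$-expansion principle, it agrees on any finitely generated submodule with a finite $\Z_p$-linear combination of Fourier coefficients. Hence, for any finite set of forms $g$, some combination of the operators $T_n/n$ has eigenvalue $\sum F_g(x_{\mathfrak a})$ on each of them. By compactness there is $\mathcal L_D\in\mathfrak h$ with
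\[ \mathcal L_D(g)=\sum_{\mathfrak a}F_g(x_{\mathfrak a})\quad\text{for all }g. \]

The canonical subgroup maps the ordinary locus into $X_0(M^2p^{2t})$, and it takes the $x_{\mathfrak a}$ to Heegner points of conductor $1$. Let $F'(x)$ be the logarithm of $x-\infty$ along $g^\flat dq/q$. The locus where the $p$-part of the level structure is multiplicative is smooth over $\Z_p$, so it maps to the N\'eron model of the Jacobian. Hence $F'$ is analytic on each ordinary residue disc. As $dF'=dF_g$, the difference $F'-F_g$ is constant on each disc. Both functions are killed by $U_p$. The $p$ points of the divisor $U_p(x)$ lie in a single disc, and every disc arises in this way. So $F'=F_g$. The degeneracy maps permute Heegner points, and we obtain
\[ \mathcal L_D(g)=\Bigl(\sum_db_d/d\Bigr)\log_g(y_D), \]
where $y_D$ is the Heegner point in $A_g(\Q(\sqrt D))$ and $A_g$ is the abelian variety of $g$.

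By Gross--Zagier \cite{GZ}, $y_D$ has infinite order exactly when the order of vanishing is $1$. Suppose that it does. A multiple of $y_D$ is a rational point of $A_g$ or of its quadratic twist, and both are simple over $\Q$. So the multiples of $y_D$ are Zariski dense. We now use the $p$-adic analytic subgroup theorem (\cite{FP}). It says that if the non-zero logarithm of an algebraic point lies in a subspace defined over $\bar\Q$, then the point lies in an algebraic subgroup whose Lie algebra is contained in that subspace. Applied to the kernel of $g\,dq/q$, it gives $\log_g(y_D)\neq0$.
\end{proof}

\begin{theorem}\label{count1}
The number of forms $g$ of type \emph{(II)} with parameter $t$, $w(g)=-1$ and $L'(g,1)=0$ is $O(p^t)$.
\end{theorem}

\begin{proof}
Let $I\subset\mathfrak h$ be generated by all the $\mathcal L_D$, and put $X:=\HH/I\HH$. For the forms in the statement, $\pi_g$ factors through $X$. As in Theorem \ref{count0}, it is enough to show that $X$ is torsion for both values of $\epsilon$.

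Suppose that $\rk X=a/b>0$. Let $\psi$ run, up to inversion, over the characters with $\psi^2$ of conductor $p^t$ and $\psi(-1)=-\epsilon$. There are $\gg p^t$ of them. The corresponding induced representations $W_\psi$ are irreducible and pairwise non-isomorphic. Let $Y$ be the torsion cokernel of a map $X^b\to\Omega^a$. Then
\[ b\dim\Hom_G(X,W_\psi)\geq a\dim W_\psi-\dim\Hom_G(Y,W_\psi). \]
By Proposition \ref{torsion}(a), the last terms add up to $O(p^t)$. Hence $\sum_\psi\dim\Hom_G(X,W_\psi)\gg p^{2t}$.

Apart from an Eisenstein part of bounded dimension, $(\HH\otimes W_\psi)_G$ is a multiplicity-free sum of representations $V_g$ with $g$ of type (II). These forms have root number $-\epsilon\psi(-1)=+1$. So $\gg p^{2t}$ forms of root number $+1$ are killed by $I$.

If such a form had $L(g,1)\neq0$, then \cite[Theorem B]{FH} would give an admissible $D$ with $L'(g\otimes\epsilon_D,1)\neq0$, and so $\mathcal L_D(g)\neq0$. Thus all these forms are exceptional, contradicting Theorem \ref{count0}.
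\end{proof}

\section{Rank results over abelian fields}

\begin{proof}[Proof of Theorem \ref{analytic}]
Write $\chi=\chi'\eta$ as follows. If $\chi^2=1$, take $\eta=\chi$ and $\chi'=1$. Otherwise let $\eta$ be the part of $\chi$ supported at the primes dividing $2Np$. Then $\eta^2=1$, $\chi'^2\neq1$, and $\chi'(q)=\pm1$ for all $q\mid2Np$.

Let $\p$ have weight $2$, with $\psi_\p$ of conductor $p^t$ and $t\geq2$. Then $g:=g_\p\otimes\eta$ is of type (II) for a tame level $M$ that belongs to a finite set. In both cases $\chi'(q)=\pm1$ for all $q\mid2Mp$.

Suppose that the theorem fails for infinitely many $\p$. Discard the finitely many $\p$ whose root number is not the generic one. Each remaining $g$ is counted either by Theorem \ref{count0} for $\chi'$ or by Theorem \ref{count1}. So are its conjugates over $\Q(\chi')$, by Shimura \cite{Sh} and \cite[Corollary V.1.3]{GZ}. Therefore $[\Q(g):\Q]=O(p^t)$.

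An automorphism fixing $g$ preserves its inertial type at $p$, so it sends $\psi_\p$ to $\psi_\p^{\pm1}$. Hence $\Q(g,\psi_\p)$ also has degree $O(p^t)$. This field contains $\Q(f_\p)$. It also contains $\mu_{p^{t-1}}$, which generates a subfield of degree $\gg p^t$. So $[C(f_\p):C]$ is bounded on an infinite set of $\p$. This contradicts Theorem \ref{hecke}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (H), Theorem \ref{analytic} applies to every character $\chi$ of $\Gal(K/\Q)$. So for all but finitely many $\p$ of weight $2$, each $L(g_\p\otimes\chi,s)$ vanishes to order $r(\chi)$ at $s=1$. For such $\p$, the $\chi$-part of the Bloch--Kato Selmer group $H^1_f(K,V_\p^\dagger)$ has dimension $r(\chi)$. This is \cite[Theorem 14.2]{Ka} when $r(\chi)=0$. When $r(\chi)=1$ it is the theorem of Gross--Zagier and Kolyvagin--Logachev (\cite{GZ}, \cite{KL}). Thus
\[ \dim H^1_f(K,V_\p^\dagger)=\sum_\chi r(\chi). \]

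For all but finitely many $\p$ there is no exceptional zero, so this group equals $\widetilde H^1_f(K,V_\p^\dagger)$. There is also an exact sequence
\[ 0\longrightarrow\widetilde H^1_f(K,\T^\dagger)_\p/\p\longrightarrow\widetilde H^1_f(K,V_\p^\dagger)\longrightarrow\widetilde H^2_f(K,\T^\dagger)_\p[\p]\longrightarrow0; \]
see \cite[\S12.7.13]{Ne} and the proof of \cite[Corollary 3.4.3]{Ho1}. The groups $\widetilde H^i_f(K,\T^\dagger)$ are finitely generated over $\cR$, so their localizations at $\p$ are free for all but finitely many $\p$. For these $\p$, the middle term has dimension equal to the rank of $\widetilde H^1_f(K,\T^\dagger)$. The theorem follows.
\end{proof}

The last step of the proof applies in every even weight, and it gives the following.

\begin{corollary}
If $K$ satisfies \emph{(H)}, then $\dim H^1_f(K,V_\p^\dagger)=\sum_\chi r(\chi)$ for all but finitely many arithmetic primes $\p$ of even weight.
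\end{corollary}

\end{document}
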